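\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\dif}{\,\mathrm{d}}

\title{Online Rounding and Edge Coloring of Bipartite Multigraphs\\ under Edge Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online rounding when the edges of a bipartite multigraph arrive in adversarial order. Each edge comes with a fractional value and must be accepted or rejected at once. We analyze a family of algorithms in which every vertex gets a single attempt to take an edge. Vertices on opposite sides that are still waiting for their attempts turn out to be positively correlated. We further prove an inequality that lets us reuse some of the vertices whose attempts failed. This gives three results:
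\begin{itemize}
\item \emph{Edge Coloring:} Bipartite multigraphs of maximum degree $\Delta=\omega(\log n)$ can be edge colored online with $(\frac85+o(1))\Delta$ colors, for arbitrary multiplicities. Greedy uses $2\Delta-1$ colors, and the published improvements require a simple graph, random order, or vertex arrivals.
\item \emph{Matching:} Any fractional matching $x$ can be rounded online so that each edge $e$ is matched with probability at least $\frac58x_e$.
\item \emph{Edge Cover:} Any fractional edge cover $x$ can be rounded online so that each edge $e$ is selected with probability at most $2\ln2\cdot x_e<1.387x_e$. For bipartite graphs, this improves the ratio $1.8$ of Byrka and Shin (2025).
\end{itemize}
\end{abstract}

\section{Introduction}

Many scheduling tasks amount to coloring the edges of a bipartite graph that is not known in advance. A network switch, for instance, receives packets that must travel from an input port to an output port. It gives each packet a time slot, and two packets that share a port need different slots. The packets come one at a time, and many of them may connect the same two ports. The switch is therefore coloring a bipartite \emph{multigraph} under \emph{edge arrivals}~\cite{AMSZ}.

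If the maximum degree is $\Delta$, then $\Delta$ colors suffice offline, while the greedy online algorithm may use $2\Delta-1$. Bar-Noy, Motwani, and Naor~\cite{BMN} proved that greedy is optimal for small degrees, and conjectured that one can do much better once $\Delta=\omega(\log n)$. For simple graphs, Blikstad, Svensson, Vintan, and Wajc~\cite{BSVW} confirmed this with $(1+o(1))\Delta$ colors.

Multigraphs are different. Naor, Srinivasan, and Wajc~\cite{NSW} showed that coloring them online is essentially equivalent to rounding \emph{arbitrary} fractional matchings online, and that such rounding must lose a constant factor. When the vertices on one side arrive together with all their edges, they obtained rounding ratio $0.652$, which Harris, Li, Raju, and Valieva~\cite{HLRV} raised to $0.68$. Both algorithms resolve the contention at an arriving vertex with all of its edges in view. Under edge arrivals, the union bound gives ratio $\frac12$, which corresponds to greedy coloring. We know of no better published bound, even for bipartite multigraphs.

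\subsection{Conceptual Contribution: One Offer per Vertex}

An edge can be matched only if both endpoints are free, so we need to understand how these two events are correlated. One may hope that opposite sides of a bipartite graph are always positively correlated. This can fail for the natural rule that accepts an available edge with a prescribed probability~\cite{MMG}.

We instead let one endpoint make an \emph{offer} to the other. A vertex is \emph{active} until it makes an offer or receives one from an active neighbor. The vertex that makes the offer stops being active whether or not it succeeds. Because of this, every bit of the old state affects at most one bit of the new state. We deduce that the indicators of being active are negatively associated once we complement one side (Theorem~\ref{thm:active}).

\subsection{Conceptual Contribution: Reusing Vertices after Failed Offers}

A vertex whose offer failed is still unmatched, and we call it \emph{spare}. Spare vertices lie outside the negatively associated family, for a good reason: if $v$ is spare because its offer to $u$ failed, then $u$ is certainly inactive.

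Our observation is that this loss comes with a gain. Whenever an offer by $v$ can deactivate $u$, directly or through other vertices, $u$ is more likely to be active while $v$ has not made its offer. Theorem~\ref{thm:spare} expresses the loss and the gain through the same quantities and cancels one against the other.

\begin{table}[t]
\centering
\caption{Summary of results for bipartite multigraphs under adversarial edge arrivals}
\label{tab:summary}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
& Algorithms & Impossibility\\
\hline
Edge Coloring (colors divided by $\Delta$) & $2$ (greedy) $\to\mathbf{1.6}+o(1)$ & $1.207$~\cite{NSW}\\
\hline
Matching & $0.5$ (union bound) $\to\mathbf{0.625}$ & $2\sqrt2-2$~\cite{NSW}\\
\hline
Edge Cover & $1.8$~\cite{BS} $\to\mathbf{1.387}$ & $1.2$ (Theorem~\ref{thm:cover-lower})\\
\hline
\end{tabular}
\end{table}

\subsection{Results and Techniques: Matching and Edge Coloring}

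\paragraph{Coloring with $1.6\Delta$ Colors.}
Our main result is an online rounding algorithm with ratio $\frac58$ (Theorem~\ref{thm:matching}). Through the reduction of Cohen, Peng, and Wajc~\cite{CPW}, which was extended to multigraphs in~\cite{NSW}, it gives an online coloring with $(\frac85+o(1))\Delta$ colors (Corollary~\ref{cor:coloring}). See Table~\ref{tab:summary}.

\paragraph{Summary of Techniques.}
Suppose a vertex is active with probability $p$. An offer to it fails at most $z=\frac{1-p}{p}$ times as often as it succeeds. We allow each vertex to waste $z/2$ units of its own probability of being active per unit of matching probability. By the AM-GM inequality, any two endpoints can divide an edge between their offers within these allowances. This alone gives ratio $\int_0^1\frac{2p}{1+p}\dif p<0.614$. To go further, a vertex accumulates probability of being spare while $p\ge\frac12$. It spends this probability once $p\le\frac38$, which lets us cut its allowance by $15\%$.

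\subsection{Results and Techniques: Edge Cover}

\paragraph{Rounding with Ratio $2\ln2$.}
Our algorithm selects each edge $e$ with probability at most $2\ln2\cdot x_e$. A vertex of fractional degree $y\le1$ is uncovered with probability at most $2^{1-y}-1$ (Theorem~\ref{thm:cover}).

\paragraph{Summary of Techniques.}
Each uncovered endpoint requests the edge with a suitable probability. The uncovered vertices then evolve just like the active vertices above. Positive correlation ensures that one endpoint's request often covers the other for free.

\subsection{Future Directions}

\paragraph{Optimal Ratios.}
We do not determine the optimal constant for any of the three problems.

\paragraph{General Graphs.}
Our algorithms need not know the bipartition, but the analysis uses it. In a triangle, the endpoints of the last edge can be negatively correlated.

\paragraph{Running Time.}
The algorithms use exact probabilities of events in their own execution. These can be computed in exponential time by maintaining the distribution of the state. We expect that sampling would suffice, but we do not prove a polynomial running time.

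\subsection{Related Works}

\paragraph{Online Edge Coloring and Matching.}
Aggarwal, Motwani, Shah, and Zhu~\cite{AMSZ} gave a near-optimal coloring of bipartite multigraphs of very large degree in random order. For simple graphs in adversarial order, the result of~\cite{BSVW} was preceded by~\cite{CPW,SW,KLSST}. If no fractional solution is supplied, online matching under edge arrivals admits no constant competitive ratio above $\frac12$~\cite{GKMSW}.

\paragraph{Controlling Correlation.}
Several of our ingredients have precedents. Discarding a vertex after an unsuccessful bid is used under vertex arrivals in~\cite{BDM,NSW}. Calibrating a coin by the exact probability that vertices are available is standard in online contention resolution~\cite{EFGT}. Aminian, Niazadeh, and Nuti~\cite{ANN} exploit positive correlation across the bipartition for Gibbs distributions, with the fractional solution known in advance. Offers from one side act like steps of coalescing random walks, whose negative correlation was studied by van den Berg and Kesten~\cite{BK}. Finally, bounding the probability that a vertex is unselected by a function of its fractional degree follows the literature on online correlated selection~\cite{GHHNYZ}.

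\section{Preliminaries}

\paragraph{Notations.}
Let $a^+=\max\{a,0\}$. All constants hidden by $O(\cdot)$ are absolute.

\subsection{Online Rounding under Edge Arrivals}

An oblivious adversary fixes a finite bipartite multigraph on $n$ vertices with sides $L$ and $R$, an order of its edges, and values $x_e\in[0,1]$. On seeing $e$ and $x_e$, the algorithm irrevocably decides whether to select $e$. The \emph{load} $y_v$ of a vertex is the total value of its edges so far.

\paragraph{Matching.}
The loads never exceed $1$, and the selected edges must form a matching. The ratio is $\alpha$ if every edge $e$ is selected with probability at least $\alpha x_e$.

\paragraph{Edge Cover.}
Every vertex of load at least $1$ must have a selected edge. The ratio is $C$ if every edge $e$ is selected with probability at most $Cx_e$.

\paragraph{Edge Coloring.}
There are no values. The algorithm knows $n$ and $\Delta$, and it colors each edge on arrival so that edges with a common endpoint get different colors.

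\subsection{Negative Association}

A random vector $Z$ is \emph{negatively associated}~\cite{JP} if $\E[f(Z)g(Z)]\le\E f(Z)\cdot\E g(Z)$ for all non-decreasing $f$ and $g$ that depend on disjoint sets of coordinates. The inequality is reversed if one of the two functions is non-increasing instead.

\section{Offer Processes}

\subsection{Model}

Every vertex is \emph{active}, \emph{spare}, or \emph{closed}, and all vertices start active. An \emph{offer process} is a finite sequence of the following operations. The sequence and its parameters are deterministic, and different operations use independent coins.

\begin{tcolorbox}
\textbf{Offer from $i$ to a neighbor $j$, with parameters $h$ and $\kappa$}\\[1ex]
The offer \emph{fires} with probability $h$. If it fires, it is \emph{marked} with probability $\kappa$, and:
\begin{enumerate}
\item Suppose $i$ is active. If $j$ is active, or if $j$ is spare and the offer is marked, then match $i$ with $j$ and close both. Otherwise, make $i$ spare.
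\item If the offer is marked and $j$ is spare, then close $j$, whatever the state of $i$.
\end{enumerate}
\textbf{Retirement of $i$, with parameter $h$}\\[1ex]
It fires with probability $h$. If it fires and $i$ is active, make $i$ spare.
\end{tcolorbox}

An offer is \emph{plain} if $\kappa=0$. Active and spare vertices are unmatched, so the process builds a matching. We write $p_v$ for the current probability that $v$ is active, and let $z_v=(1-p_v)/p_v$.

\subsection{Active Vertices}

For $u\in L$, let $Z_u$ indicate that $u$ is active. For $v\in R$, let $Z_v$ indicate that $v$ is \emph{not} active.

\begin{theorem}\label{thm:active}
After any offer process, $Z$ is negatively associated. In particular, any $u\in L$ and $v\in R$ are both active with probability at least $p_up_v$.
\end{theorem}

\begin{proof}
Consider $a\in L$ and $b\in R$. When an operation fires, it applies one of the following maps $\Phi$:
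\begin{align*}
\text{offer from $a$ to $b$:}&\quad (Z_a,Z_b)\mapsto(0,\,Z_a\vee Z_b), &
\text{retirement of $a$:}&\quad Z_a\mapsto0,\\
\text{offer from $b$ to $a$:}&\quad (Z_a,Z_b)\mapsto(Z_a\wedge Z_b,\,1), &
\text{retirement of $b$:}&\quad Z_b\mapsto1.
\end{align*}
Each map is monotone, and each input coordinate affects at most one output coordinate. Further, $Z_a$ can only decrease, $Z_b$ can only increase, and no other coordinate changes.

The initial vector is deterministic and hence negatively associated. Suppose that $Z$ is negatively associated before an operation. Take non-decreasing $f,g$ on disjoint sets of coordinates. Let $f_0=\E f(Z)$ and $f_1=\E f(\Phi Z)$, and define $g_0,g_1$ likewise. The functions $f\circ\Phi$ and $g\circ\Phi$ are again non-decreasing and depend on disjoint sets. Thus the new vector $Z'$ satisfies
\begin{align*}
\E[f(Z')g(Z')]&\le(1-h)f_0g_0+hf_1g_1\\
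&=\E f(Z')\cdot\E g(Z')+h(1-h)(f_1-f_0)(g_1-g_0).
\end{align*}
If one of the functions depends on neither $Z_a$ nor $Z_b$, the last term is zero. Otherwise, one depends on $Z_a$ but not $Z_b$, and the other on $Z_b$ but not $Z_a$. The expectation of the former cannot increase and that of the latter cannot decrease. The last term is then at most zero.
\end{proof}

\subsection{Spare Vertices}
\label{sec:spare}

The \emph{own operations} of a vertex $v$ are its retirements and the offers from $v$. We designate some of them as \emph{credited}. Each credited operation must be a retirement or a plain offer, and it must precede all non-plain offers to $v$. Its \emph{credit} is $h\,p_v\,\rho$, where
\begin{equation}\label{eq:credit}
\rho=1\ \text{ for a retirement},\qquad
\rho=\min\Big\{\frac13,\ \frac{1-\sigma}{1+\sigma z_v}\Big\}\ \text{ for an offer to $j$}.
\end{equation}
Here $\sigma=\Pr[j\text{ active}\mid v\text{ active}]$, and all probabilities are taken just before the operation. We assume $p_v>0$ throughout.

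Let $G_v$ be the total credit of $v$. Let $\xi_v$ be the probability that no offer to $v$ has been marked, and let $T_v=\xi_vG_v$. The next theorem lets us treat $T_v$ as a probability of being spare that any neighbor can rely on.

\begin{theorem}\label{thm:spare}
Let $u$ and $v$ be on opposite sides, let $\kappa\in[0,1]$, and let $\theta=p_v+\kappa T_v$. If $\kappa\xi_v\le3\theta$, then
\[
\Pr[u\text{ active},\,v\text{ active}]+\kappa\cdot\Pr[u\text{ active},\,v\text{ spare}]\ \ge\ \theta\,p_u.
\]
\end{theorem}

By symmetry, assume $u\in L$ and $v\in R$. Let $\pi_t$ be the probability that $t$ is the first own operation of $v$ to fire. Write $\Pr_0$ and $\E_0$ for the offer process in which no own operation of $v$ fires, and let
\[
q=\Pr_0[u\text{ is active at the end}].
\]
Theorem~\ref{thm:active} applies to this process too.

Fix an own operation $t$, and let $Z$ be the vector just before it. Let $N=1-Z_v$ and $n_t=\E_0N$. In the original process, the value of $p_v$ just before $t$ is at most $n_t$, and $h\,p_v=\pi_tn_t$. Hence
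\begin{equation}\label{eq:G}
G_v=\sum_{t\text{ credited}}\pi_t\,n_t\,\rho_t.
\end{equation}

Let $f(Z)=\Pr_0[u\text{ is active at the end}\mid Z]$. This function is non-decreasing because all maps $\Phi$ are monotone. It does not depend on $Z_v$, since $Z_v$ affects other coordinates only through offers from $v$. If $t$ is an offer to $j$, let $f^-$ be $f$ with the argument $Z_j$ set to $0$. If $t$ is a retirement, let $f^-=f$. Define
\[
X_t=\E_0\big[(f-f^-)N\big]\ \ge\ 0.
\]

\begin{lemma}\label{lem:gain}
We have $p_u=q-\sum_t\pi_tX_t$ and $\Pr[u\text{ active},\,v\text{ active}]\ge p_vq$.
\end{lemma}

\begin{proof}
Suppose $t$ is the first own operation to fire. Outside coordinate $v$, its only effect on $Z$ is to set $Z_j=0$ when it is an offer to $j$ and $N=1$. Afterwards $v$ is inactive, so its later operations do not change $Z$. Hence $u$ ends up active with conditional probability $q-X_t$. This proves the first claim.

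Vertex $v$ is active at the end only if none of its own operations fires. Conditioned on that event, Theorem~\ref{thm:active} shows that $u$ is active with probability at least $q$ given that $v$ is active. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:loss}
We have $\Pr[u\text{ active},\,v\text{ spare}]\ge\xi_v\sum_{t\text{ credited}}\pi_t\,\rho_t\,(n_tq-X_t)$.
\end{lemma}

\begin{proof}
Suppose a credited operation $t$ is the first own operation to fire. It makes $v$ spare exactly when $S=1$, where $S=N$ for a retirement and $S=N(1-Z_j)$ for an offer to $j$. In that case it changes no coordinate other than $Z_v$.

Vertex $v$ then stays spare if no offer to $v$ is marked. This event has probability $\xi_v$ and depends only on coins after $t$. Conditioning on it keeps the coins independent and lowers the firing probabilities of offers to $v$. Outside coordinate $v$, such an offer only sets one coordinate to $0$. By monotonicity, $u$ still ends up active with probability at least $f(Z)$. It therefore suffices to show that
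\[
\E_0[fS]\ge\rho_t(n_tq-X_t).
\]

Negative association gives $\E_0[fN]\ge n_tq$, which settles the case of a retirement.

For an offer to $j$, we have $fS=f^-S$ and $\sigma=\Pr_0[Z_j=1\mid N=1]\ge\E_0Z_j$. The function $f^-$ depends on neither $Z_v$ nor $Z_j$. Two more applications of negative association give
\begin{align*}
\E_0[f^-S]&\ \ge\ \E_0f^-\cdot n_t(1-\sigma),\\
\E_0[f^-NZ_j]&\ \le\ \E_0[f^-Z_j]\ \le\ \E_0f^-\cdot\sigma.
\end{align*}
The two left-hand sides add up to $\E_0[f^-N]$. Hence
\[
\E_0[f^-S]\ \ge\ \frac{n_t(1-\sigma)}{n_t(1-\sigma)+\sigma}\,\E_0[f^-N]\ \ge\ \rho_t\,\E_0[f^-N],
\]
where the last step uses that $1/n_t\le1+z_v$ just before $t$. Finally, $\E_0[f^-N]=\E_0[fN]-X_t\ge n_tq-X_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spare}]
Offers have $\rho_t\le\frac13$, and retirements have $X_t=0$. By Equation~\eqref{eq:G} and the two lemmas, the left-hand side of the theorem is at least
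\[
\theta q-\frac{\kappa\xi_v}{3}\sum_t\pi_tX_t\ \ge\ \theta\Big(q-\sum_t\pi_tX_t\Big)=\theta\,p_u.\qedhere
\]
\end{proof}

\section{Matching and Edge Coloring}

\subsection{The Rounding Algorithm}

Call a vertex \emph{young} if $p_v\ge\frac12$, that is, $z_v\le1$. Call it \emph{old} if $p_v\le\frac38$, that is, $z_v\ge\frac53$. Its \emph{allowance} is
\[
w_v=w(p_v)=
\begin{cases}
\frac{17}{40}z_v&\text{if $v$ is old;}\\[.5ex]
\frac12z_v&\text{otherwise.}
\end{cases}
\]
A vertex is young if and only if $w_v\le\frac12$. These notions depend only on the input, not on the realized states.

Fix a sufficiently small absolute constant $\eta>0$. When an edge $e$ arrives, we divide $0.6251\,x_e$ into pieces of size at most $\eta$ and run one \emph{step} for each piece. We select $e$ if one of these steps matches its endpoints. All quantities in the box refer to the start of the step.

\begin{tcolorbox}
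\textbf{Offer Rounding for Matching}\\[1ex]
For a step of size $\mu$ with endpoints $u$ and $v$, named so that $w_u\le w_v$:
\begin{enumerate}
\item Choose shares with $\phi_u+\phi_v=1$.
\begin{itemize}
\item If $u$ is young, let $\phi_v=\min\{1,\frac{w_v}{2w_u}\}$, read as $1$ when $w_u=0$.
\item Otherwise, let $\phi_u=\frac{w_u}{2w_v}$.
\end{itemize}
\item For $(i,j)\in\{(u,v),(v,u)\}$, reading $0/0$ as $0$, let
\begin{gather*}
\theta_i=\max\Big\{p_j,\ \frac{\phi_i}{\phi_i+w_i}\Big\},\qquad
\kappa_i=\frac{\theta_i-p_j}{T_j},\\
\sigma_i=\Pr[j\text{ active}\mid i\text{ active}]+\kappa_i\Pr[j\text{ spare}\mid i\text{ active}],\\
\ell_i=\phi_i/\sigma_i,\qquad
r_i=1+w_i-\ell_i-\ell_j\Pr[i\text{ active}\mid j\text{ active}].
\end{gather*}
\item For each $(i,j)$ in turn, run an offer from $i$ to $j$ with parameters $\mu\ell_i/p_i$ and $\kappa_i$.
\item For each endpoint $i$, run a retirement with parameter $\mu r_i/p_i$.
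\end{enumerate}
The own operations of a young endpoint are credited.
\end{tcolorbox}

Here $\sigma_i$ is the success rate of an offer from an active $i$, and $\theta_i$ is a rate that keeps $i$ within its allowance. The retirement uses up what remains of the allowance.

\begin{theorem}\label{thm:matching}
\textbf{Offer Rounding for Matching} is well defined on every bipartite multigraph, and it matches each edge $e$ with probability at least $\frac58x_e$.
\end{theorem}

\begin{corollary}\label{cor:coloring}
There is a randomized online algorithm that, with probability $1-O(1/n)$, colors any bipartite multigraph with $\Delta=\omega(\log n)$ under edge arrivals using $(\frac85+o(1))\Delta$ colors.
\end{corollary}

The analysis maintains the following invariant at the start of every step:
\begin{equation}\label{eq:inv}
p_v\ge0.01\ \text{ for all $v$},\qquad
G_v\ge0.05\ \text{ and }\ T_v\ge\tau(p_v)\ \text{ for all old $v$},
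\end{equation}
where
\[
\tau(p)=\frac3{17}\int_0^p\frac{20(1-s)}{17+23s}\dif s.
\]

\subsection{Analysis of a Single Step}

Throughout this subsection we assume~\eqref{eq:inv}, and $(i,j)$ is either ordering of the endpoints. Define the \emph{excess} $e_i=(\phi_iz_j-w_i)^+$. The definition of $\theta_i$ gives
\begin{equation}\label{eq:excess}
(\theta_i-p_j)(\phi_i+w_i)=p_j\,e_i,
\end{equation}
and the offer from $i$ is plain unless $e_i>0$.

\begin{lemma}\label{lem:shares}
The shares satisfy:
\begin{enumerate}
\item[(a)] $2\phi_iw_j\le w_i$;
\item[(b)] if $e_i>0$, then $j$ is old and $i$ is not young;
\item[(c)] $e_i\,p_j/p_i\le\frac3{34}z_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w_u=0$, then $z_u=\phi_u=0$ and all claims are immediate. Otherwise, let $\lambda=w_v/w_u\ge1$.

(a) If $u$ is young, then $2\phi_vw_u\le w_v$ and $2\phi_uw_v=\lambda(2-\lambda)^+w_u\le w_u$. If $u$ is not young, then $2\phi_uw_v=w_u$ and $2\phi_vw_u=\frac1\lambda(2-\frac1\lambda)w_v\le w_v$.

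(b) If $j$ is not old, then $z_j=2w_j$, and (a) gives $e_i=0$. If $j$ is old and $i$ is young, then $i=u$ and $\lambda\ge\frac{17}{12}$. So $\lambda(2-\lambda)^+\le1-\frac{25}{144}<\frac{17}{20}$, and $\phi_uz_v=\frac{20}{17}\cdot2\phi_uw_v\le w_u$.

(c) By (b), we may assume that $j$ is old and neither endpoint is young. Every vertex $k$ has $z_k\le\frac{40}{17}w_k$, with equality for $k=j$.

If $j=v$, then $z_u\le z_v$ and so $p_v/p_u\le1$. Also $e_u=\frac3{20}\phi_uz_v\le\frac3{40}z_v$.

If $j=u$, then $z_v\le\lambda z_u$ and so $p_u/p_v\le\lambda$. Therefore
\[
\frac{e_v\,p_u}{p_v}\le\frac{z_u}{2}\Big(2\lambda-1-\frac{17}{20}\lambda^2\Big)^+\le\frac{z_u}{2}\Big(\frac{20}{17}-1\Big)=\frac3{34}z_u.\qedhere
\]
\end{proof}

The probabilities $p_v$ never increase. Hence part (b) shows that the credited operations meet the requirements of Subsection~\ref{sec:spare}.

\begin{lemma}\label{lem:valid}
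We have $\kappa_i\in[0,1]$, $\sigma_i\ge\theta_i$, $\ell_i\le\phi_i+w_i$, and $r_i\ge0$. Every firing probability in the step is $O(\mu)$.
\end{lemma}

\begin{proof}
If $e_i=0$, then $\kappa_i=0$, and $\sigma_i\ge p_j=\theta_i$ by Theorem~\ref{thm:active}.

Otherwise $j$ is old, and Lemma~\ref{lem:shares}(a) gives $\theta_i\le1/(1+2w_j)=20p_j/(17+3p_j)$. Hence
\[
\theta_i-p_j\le\frac{3p_j(1-p_j)}{17+3p_j}\le\tau(p_j)\le T_j,
\]
where the middle inequality is verified in Appendix~\ref{app:tau}. So $\kappa_i\le1$. The same bound on $\theta_i$ gives $\theta_i-p_j\le\frac3{20}\theta_i$, and thus
\[
\kappa_i\xi_j=\frac{\theta_i-p_j}{G_j}\le3\theta_i.
\]
Theorem~\ref{thm:spare} now yields $\sigma_i\ge\theta_i$.

In both cases $\ell_i\le\phi_i/\theta_i\le\phi_i+w_i$. Since $\ell_j\Pr[i\text{ active}\mid j\text{ active}]\le\ell_j\sigma_j=\phi_j$, we get $r_i\ge0$. Finally, $1/p_i$ and $w_i$ are bounded by~\eqref{eq:inv}.
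\end{proof}

We next bound the rate at which a young vertex earns credit. For $p\ge\frac12$ and $z=(1-p)/p$, let
\[
c(p)=\frac z2-\frac{z^2}{\min\{4,\,2+3z\}}.
\]

\begin{lemma}\label{lem:credit}
If $i$ is young, then
\[
r_i+\ell_i\min\Big\{\frac13,\ \frac{1-\sigma_i}{1+\sigma_iz_i}\Big\}\ \ge\ c(p_i).
\]
\end{lemma}

\begin{proof}
We drop the subscript $i$. Both offers of the step are plain by Lemma~\ref{lem:shares}(b), so $r=\frac z2-\ell(1-\sigma)$. The left-hand side therefore equals $\frac z2-\max\{A,B\}$, where
\[
A=\frac{\ell(1-\sigma)\sigma z}{1+\sigma z},\qquad B=\ell\Big(\frac23-\sigma\Big).
\]

We first show that $A\le z^2/(2+3z)$. If $\sigma\le2/(2+z)$, this follows from $\ell(1-\sigma)\le\frac z2$ and $\frac{\sigma z}{1+\sigma z}\le\frac{2z}{2+3z}$. Otherwise, it follows from $\ell\sigma=\phi\le1$ and $\frac{1-\sigma}{1+\sigma z}\le\frac z{2+3z}$.

It remains to show that $B\le z^2/4$. Since $\sigma\ge p_j$, we have $B\le\phi(2z_j-1)/3$. We may assume $\phi>0$ and $z_j>\frac12$, and then $z>0$ by Lemma~\ref{lem:shares}(a). There are three cases.

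\emph{Case 1: $i=v$.} Both endpoints are young, $z_j\le z$, and $\phi\le z/(2z_j)$. Thus
\[
B\le\frac z6\Big(2-\frac1{z_j}\Big)\le\frac{2z-1}{6}\le\frac{z^2}{6}.
\]

\emph{Case 2: $i=u$ and $j$ is not old.} Here $\phi=1-z_j/(2z)$, so $z>\frac14$. Two applications of the AM-GM inequality give
\[
B\le\frac{(4z-2z_j)(2z_j-1)}{12z}\le\frac{(4z-1)^2}{48z}\le\frac{4\,(4z/3)^3}{48z}<\frac{z^2}{4}.
\]

\emph{Case 3: $i=u$ and $j$ is old.} Here $\phi=1-\frac{17z_j}{40z}$. As a function of $z_j$, the product $\phi(2z_j-1)$ is a concave quadratic with its maximum at $\frac{20}{17}z+\frac14<\frac53$. So it is at most its value at $z_j=\frac53$, and
\[
B\le\frac79\Big(1-\frac{17}{24z}\Big)\le\frac79\cdot\frac7{24}\,z^2<\frac{z^2}{4}.
\]
The second inequality holds because $z^{-2}-\frac{17}{24}z^{-3}$ is increasing on $(0,1]$.
\end{proof}

\begin{lemma}\label{lem:step}
A step of size $\mu$ matches its endpoints with probability at least $\mu-O(\mu^2)$. For each endpoint $i$:
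\begin{enumerate}
\item[(a)] $p_i$ decreases by $(1+w_i)\mu\pm O(\mu^2)$;
\item[(b)] if $i$ is young, $G_i$ increases by at least $c(p_i)\mu-O(\mu^2)$;
\item[(c)] if $i$ is old, $T_i$ decreases by at most $\frac3{34}z_i\mu$; if $i$ is not old, $\xi_i$ remains $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two or more of the four operations fire with probability $O(\mu^2)$. Up to this error, we may evaluate each operation against the state at the start of the step. The offer from $i$ then creates a match with probability $\mu\ell_i\sigma_i=\mu\phi_i$, and the two shares sum to $1$. Vertex $i$ is deactivated with probability
\[
\mu\big(\ell_i+\ell_j\Pr[i\text{ active}\mid j\text{ active}]+r_i\big)=(1+w_i)\mu.
\]
This proves the first claim and (a).

The probabilities in~\eqref{eq:credit} change by $O(\mu)$ during the step, because $p_i\ge0.01$. So (b) follows from Lemma~\ref{lem:credit}.

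For (c), the offer from $j$ multiplies $\xi_i$ by $1-\kappa_j\mu\ell_j/p_j$. This factor is $1$ unless $i$ is old. If $i$ is old, then $G_i$ does not change, and $T_i$ decreases by
\[
\frac{(\theta_j-p_i)\,\mu\ell_j}{p_j}\le\frac{\mu\,e_j\,p_i}{p_j}\le\frac3{34}z_i\mu,
\]
by Lemma~\ref{lem:valid}, Equation~\eqref{eq:excess}, and Lemma~\ref{lem:shares}(c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:matching}}

We use three numerical facts, verified in Appendix~\ref{app:integrals}:
\begin{equation}\label{eq:numbers}
\int_{0.01}^1\frac{\dif p}{1+w(p)}>0.62515,\qquad
\int_{1/2}^1\frac{c(p)\dif p}{1+w(p)}>0.0522,\qquad
\tau\Big(\frac38\Big)<0.052.
\end{equation}

Invariant~\eqref{eq:inv} holds initially. Suppose that it held at the start of every step so far. For small $\eta$, all these steps were well defined by Lemma~\ref{lem:valid}. Fix a vertex $v$. The values $p_v$, $G_v$, and $\xi_v$ change only in steps at $v$.

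By Lemma~\ref{lem:step}(a), sums over these steps are Riemann sums. Precisely, let $\psi$ be a fixed function that is Lipschitz on each of finitely many intervals partitioning $[0.005,1]$. Then
\[
\sum_{\text{steps at }v}\psi(p)\,\mu=\int_{p_v}^1\frac{\psi(p)\dif p}{1+w(p)}\pm O(\eta),
\]
where $p$ on the left is the value at the start of the step. Indeed, a step that meets a breakpoint of $\psi$ or $w$ contributes an error of $O(\eta)$, and there are $O(1)$ such steps. Every other step contributes $O(\mu^2)$, and the step sizes at $v$ sum to at most $0.6251$. We use three choices of $\psi$.

First, take $\psi=1$. The integral is at most $0.6251+O(\eta)$, so $p_v\ge0.01$ by~\eqref{eq:numbers}.

Next, suppose $v$ is old, and take $\psi=c$ on $[\frac12,1]$ and zero elsewhere. Lemma~\ref{lem:step}(b) gives $G_v\ge0.0522-O(\eta)\ge0.05$.

Finally, take $\psi(p)=\frac3{34}\cdot\frac{1-p}{p}$ for $p\le\frac38$ and zero elsewhere. On this range, $\psi/(1+w)$ is the derivative of $\tau$. Lemma~\ref{lem:step}(c) gives
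\[
T_v\ \ge\ G_v-\Big(\tau\Big(\frac38\Big)-\tau(p_v)\Big)-O(\eta)\ \ge\ \tau(p_v).
\]

Hence the invariant persists when $\eta$ is a small enough absolute constant. At most one step of an edge $e$ can create a match. Summing over its steps, $e$ is matched with probability at least $(1-O(\eta))\cdot0.6251\,x_e\ge\frac58x_e$.\qed

\subsection{Proof of Corollary~\ref{cor:coloring}}

We include the reduction of~\cite{CPW,NSW} in the form that we need. Let $\alpha=\frac58$, let $\varepsilon=(\ln(n\Delta)/\Delta)^{1/4}=o(1)$, and let $K=\lceil\varepsilon^2\Delta\rceil\le2\varepsilon^2\Delta$. Define $D_k=\Delta-k(\alpha-2\varepsilon)K$.

There is one \emph{phase} for each $k\ge0$ with $D_k\ge\varepsilon\Delta$. Phase $k$ owns $K$ colors. For each of them it runs an independent copy of our rounding algorithm, with $x_e=1/D_k$. An arriving edge visits the phases in order. In each phase it is given to all $K$ copies. If some copy matches it, it takes the color of the first such copy. Otherwise it moves on. An edge skips phase $k$ if it would raise a degree in that phase above $D_k$. Edges that pass through all phases are colored greedily with new colors. The coloring is always proper.

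Condition on the coins of the phases before $k$, which fixes the edges that reach phase $k$. Suppose these edges have maximum degree at most $D_k$. By Theorem~\ref{thm:matching}, the expected number of edges at a given vertex that leave the phase uncolored is at most
\[
D_k\Big(1-\frac\alpha{D_k}\Big)^K\le D_k-\alpha K+\frac{K^2}{2D_k}\le D_k-(\alpha-\varepsilon)K.
\]
Changing one of the $K$ independent matchings changes this number by at most $1$. By the bounded differences inequality, it exceeds $D_{k+1}$ with probability at most $e^{-2\varepsilon^2K}\le(n\Delta)^{-2}$.

There are $O(\Delta)$ phases, so all degree bounds hold with probability $1-O(1/n)$. In that case the greedy stage sees maximum degree below $\varepsilon\Delta$. The number of colors is then at most
\[
\frac{\Delta}{\alpha-2\varepsilon}+K+2\varepsilon\Delta=\Big(\frac85+o(1)\Big)\Delta.\tag*{\qed}
\]

\section{Edge Cover}

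In this section, $p_v$ denotes the probability that $v$ is currently uncovered.

\begin{tcolorbox}
\textbf{Offer Rounding for Edge Cover}\\[1ex]
When $e=\{u,v\}$ arrives, with $p_u\ge p_v$, let $\gamma=2\ln2\cdot x_e$.
\begin{enumerate}
\item If $\gamma\ge1$, let $h_u=h_v=1$. Otherwise, let
\[
d=1-\sqrt{1-\gamma},\qquad b=\min\{p_v,d\},\qquad a=\min\Big\{p_u,\ 1-\frac{1-\gamma}{1-b}\Big\},
\]
and let $h_u=a/p_u$ and $h_v=b/p_v$, reading $0/0$ as $0$.
\item Each endpoint $i$ flips an independent coin that is heads with probability $h_i$.
\item Select $e$ if some uncovered endpoint gets heads.
\end{enumerate}
\end{tcolorbox}

\begin{theorem}\label{thm:cover}
On a bipartite multigraph, \textbf{Offer Rounding for Edge Cover} selects each edge $e$ with probability at most $2\ln2\cdot x_e$. At all times $p_v\le(2^{1-y_v}-1)^+$. In particular, every vertex of load at least $1$ is covered with probability $1$.
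\end{theorem}

\begin{lemma}\label{lem:cover}
Let $0\le d\le p\le1$ and $\gamma=2d-d^2$. Then $(p-d)(1-d)\le(1+p)e^{-\gamma/2}-1$.
\end{lemma}

\begin{proof}
Both sides are affine in $p$. At $p=1$, the claim is $1-\gamma/2\le e^{-\gamma/2}$. At $p=d$, it is $d-d^2/2\le\ln(1+d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Regard the uncovered vertices as active. An arrival changes the active set exactly as a plain offer from $u$ to $v$ followed by a plain offer from $v$ to $u$, with parameters $h_u$ and $h_v$. By Theorem~\ref{thm:active}, the probability $P$ that both endpoints are uncovered just before the arrival is at least $p_up_v$.

We show that $e$ is selected with probability at most $\gamma$, and that the new probability $p_i'$ of each endpoint satisfies
\begin{equation}\label{eq:cover}
p_i'\le\big((1+p_i)\,e^{-\gamma/2}-1\big)^+.
\end{equation}
Since $e^{-\gamma/2}=2^{-x_e}$, the theorem then follows by induction. If $\gamma\ge1$, both endpoints end up covered and there is nothing more to prove.

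Suppose $\gamma<1$. The edge is selected with probability
\[
a+b-h_uh_vP\ \le\ 1-(1-a)(1-b)\ \le\ \gamma.
\]
Vertex $u$ stays uncovered exactly when it was uncovered, it gets tails, and $v$ does not cause a selection. Hence
\[
p_u'=(1-h_u)(p_u-h_vP)\le(p_u-a)(1-b),
\]
and likewise $p_v'\le(p_v-b)(1-a)$.

If $p_v\ge d$, then $a=b=d$, and Lemma~\ref{lem:cover} gives~\eqref{eq:cover} for both endpoints. If $p_v<d$, then $b=p_v$ and $p_v'=0$. If in addition $a=p_u$, then $p_u'=0$. In the remaining case, $(1-a)(1-b)=(1-d)^2$ and $b<d<a<p_u$. Thus
\[
p_u'\le(1-d)^2-(1-p_u)(1-b)\le(p_u-d)(1-d),
\]
and Lemma~\ref{lem:cover} applies again.
\end{proof}

Offline, bipartite edge covers can be rounded without loss. For completeness, we record a simple example showing that this is impossible online.

\begin{theorem}\label{thm:cover-lower}
No online rounding algorithm for bipartite edge cover has ratio below $\frac65$.
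\end{theorem}

\begin{proof}
All edges have value $\frac12$. Reveal two disjoint paths with two edges each, one centered in $L$ and one in $R$. Then join a uniformly random end of the first path to an independent uniformly random end of the second. Finally, join the two remaining ends.

Let $s,s'\in\{\frac12,1\}$ be the fractions of edges selected in the two paths. Given these choices, the fifth edge must be selected with probability at least $1-ss'$. In all four cases, $1-ss'+\frac34(s+s')\ge\frac32$. Taking expectations, an algorithm with ratio $C$ satisfies $\frac C2+\frac34C\ge\frac32$.
\end{proof}

\appendix

\section{Deferred Calculations for Univariate Functions}

\subsection{Lower Bound on $\tau$}
\label{app:tau}

We show that $3p(1-p)/(17+3p)\le\tau(p)$ for $0\le p\le\frac38$. Both sides vanish at $0$. The derivative of the left side is at most $\frac3{17}(1-2p)$. It therefore suffices that $(1-2p)(17+23p)\le20(1-p)$. This is equivalent to $46p^2-9p+3\ge0$, which holds because the discriminant is negative.

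\subsection{Proof of Equation~\eqref{eq:numbers}}
\label{app:integrals}

We use the bounds
\[
\ln\tfrac{16}{11}<0.37470,\qquad
\ln\tfrac{205}{136}<0.41036,\qquad
\ln\tfrac65<0.18233,\qquad
\ln\tfrac{16}{15}>0.06453.
\]

The function $1/(1+w(p))$ equals $2p/(1+p)$ for $p>\frac38$, and $40p/(17+23p)$ for $p\le\frac38$. Hence
\[
\int_0^1\frac{\dif p}{1+w(p)}
=\frac54-2\ln\frac{16}{11}+\frac{40}{23}\Big(\frac38-\frac{17}{23}\ln\frac{205}{136}\Big)>0.62527.
\]
The interval $[0,0.01]$ contributes at most $\frac{20}{17}\cdot10^{-4}<0.00012$. This proves the first inequality.

For the second, note that $2+3z\le4$ if and only if $p\ge\frac35$. Thus
\begin{align*}
\int_{1/2}^1\frac{c(p)\dif p}{1+w(p)}
&=\int_{1/2}^{3/5}\frac{(1-p)(3p-1)}{2p(1+p)}\dif p+\int_{3/5}^1\frac{1-p}{3-p}\dif p\\
&=\frac14-\frac52\ln\frac65+4\ln\frac{16}{15}\ >\ 0.0522.
\end{align*}

For the third,
\[
\tau\Big(\frac38\Big)=\frac3{17}\Big(\frac{800}{529}\ln\frac{205}{136}-\frac{15}{46}\Big)<0.052.
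\]

\end{document}
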